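\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Erd\H{o}s--Szekeres products with distinct exponents]
{An Erd\H{o}s--Szekeres product with $n$ distinct exponents has maximum
at least $\exp\exp\big((\log n)^{1/3-o(1)}\big)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Erd\H{o}s and Szekeres asked how small the maximum of
$|\prod_{i\le n}(1-z^{a_i})|$ on the unit circle can be. Belov and Konyagin
showed that its logarithm can be $O((\log n)^4)$ if the exponents may repeat.
For distinct exponents, Bourgain and Chang obtained the upper bound
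$n^{1/2+o(1)}$. We prove that for distinct exponents of any size the logarithm
is at least $\exp((\log n)^{1/3-o(1)})$. Thus the two problems have different
orders of growth. We do not reach a power of $n$.
\end{abstract}

\maketitle

\section{Definitions and main result}\label{result}

For positive integers $a_1,\dots,a_n$, the polynomial $\prod_i(1-z^{a_i})$ is
called an \textbf{Erd\H{o}s--Szekeres product}. Put
$$
M(n):=\min_{a_1\le\dots\le a_n}\max_{|z|=1}\prod_{i=1}^n|1-z^{a_i}|,\qquad
M_*(n):=\min_{a_1<\dots<a_n}\max_{|z|=1}\prod_{i=1}^n|1-z^{a_i}|.
$$

\begin{theorem}\label{main}
For every $\eps>0$ and all $n\ge n_0(\eps)$,
$$\log M_*(n)\ge\exp\big((\log n)^{1/3-\eps}\big).$$
\end{theorem}

The problem comes from \cite{ES}, where it is shown that
$\sqrt{2n}\le M(n)\le e^{o(n)}$. The upper bound was lowered in \cite{At},
\cite{Od}, \cite{Ko}, and then to $\log M(n)=O((\log n)^4)$ in \cite{BK}.
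Distinct exponents are the subject of \cite{BC}, which proves
$\log M_*(n)=O(\sqrt{n\log n}\log\log n)$. The best published lower bound that
we know, for either function, is $2\sqrt n$ \cite{Ta}.

Two neighbouring problems now have power lower bounds: Chowla's cosine problem
\cite{Be2}, \cite{JMTZ}, and Erd\H{o}s's problem on sum-free subsets \cite{PB}.
The cosine theorem does not apply directly to products. The logarithm of a
product is a sum of dilates of a cosine sum, and the inverse operation does not
preserve one-sided bounds. From the work on sum-free sets we borrow the
M\"obius sifting of \cite{Bo} and the use of additive dimension in \cite{Be1}.
The one deep result that we quote is the Freiman--Ruzsa theorem with the bounds
of Raghavan \cite{Ra}.

We work on the discrete group $\Q$. Its compact dual is $\Gamma$, with Haar
probability measure $d\xi$. For a complex measure or a density $\sigma$ on
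$\Gamma$, let $\widehat\sigma(x):=\int\xi(x)\,d\sigma(\xi)$. We say that $v$
\textbf{majorizes} $F$, and write $F\prec v$, if $F=\widehat\sigma$ and
$v=\widehat\nu$ with $|\sigma|\le\nu$. Numbers $y_i\in\Q$ are
\textbf{dissociated} if no nontrivial sum $\sum c_iy_i$ with
$c_i\in\{-1,0,1\}$ vanishes.

The $j$-fold sumset of $Z$ is $jZ$, and its dilate is $j\cdot Z$. The average
over a finite set $X$ is $\E_X$. The M\"obius and divisor functions are $\mu$
and $\tau$. The letter $C$ and the $O$-symbols stand for absolute constants,
and $n$ is always large in terms of $\eps$.

\section{General strategy}\label{strategy}

Fix $0<\eps<1/3$ and put
$$
\ell:=(\log n)^{1/3-\eps},\quad K:=e^{\ell},\quad D:=e^{\ell^2},\quad
T:=\ell^{\eps/2},\quad d:=\ell T.
$$
Then $T$ exceeds every fixed power of $\log\log n$, and
\begin{equation}\label{budget}
\ell^2d\,T^{10}\le\log n .
\end{equation}
For the rest of the proof, suppose that $A$ is a set of $n$ positive integers
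with $\prod_{a\in A}|1-z^a|\le e^K$ on the unit circle. We shall reach a
contradiction.

Let $\bar A:=A\cup(-A)$. For $x\in\Q\setminus\{0\}$, let $\KK(x)$ be the set of
positive integers $k$ with $x/k\in\bar A$. It has at most $n$ elements. By our
assumption,
$$
g(\xi):=1+2K-2\sum_{a\in A}\log|1-\xi(a)|\ge1 .
$$
The expansion $-2\log|1-\xi(a)|=\sum_{k\ge1}(\xi(ka)+\xi(-ka))/k$ shows that
$w:=\widehat g$ is given by
\begin{equation}\label{w}
w(0)=2K+1\le3K,\qquad w(x)=\sum_{k\in\KK(x)}\frac1k\quad(x\ne0).
\end{equation}
In particular $w\ge1_{\bar A}$. The terms with a fixed $k\le n$ have $L^2$ norm
$\sqrt{2n}/k$, and those with a fixed $a$ and $k>n$ have norm at most
$\sqrt{2/n}$. Therefore
\begin{equation}\label{g}
\|g\|_1\le3K,\qquad\|g\|_2\le K\sqrt n\le n .
\end{equation}

We recover $\bar A$ from $w$ by sifting, as in \cite{Bo}. Let $\Pi$ be the
product of the primes up to $100n$, and put
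$$
f(x):=1_{x\ne0}\sum_{j\mid\Pi}\frac{\mu(j)}j\,w(x/j),\qquad
u(x):=3K\,1_{x=0}+\sum_{j\mid\Pi}\frac1j\,w(x/j).
$$
For $x\ne0$, the number $f(x)$ is the sum of $1/k$ over those $k\in\KK(x)$ that
are coprime to $\Pi$. Each function $w(\cdot/j)$ is the transform of a positive
measure, and the value removed from $f$ at $0$ lies in $[0,3K]$. Hence
\begin{equation}\label{fu}
|f-1_{\bar A}|\le\frac1{100},\quad f\prec u,\quad u(0)\le K^2,\quad
0\le u(x)\le\sum_{k\in\KK(x)}\frac{\tau(k)}k\quad(x\ne0).
\end{equation}

The idea is to compare two facts about $u$. Its formula forces it to be small
at nearly all points. On the other hand, a finite set of integers has an edge,
and a majorant of its indicator must pay for this edge with large values. We
begin with bounds valid at every nonzero point.

\begin{theorem}\label{pointwise}
For every $x\ne0$ we have $w(x)\le C\ell$, $u(x)\le C\ell^2$, and
$$\sum_{k\in\KK(x),\,k>D}\frac{\tau(k)}k\le1 .$$
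\end{theorem}

The words ``nearly all'' will refer to the following sets.

\begin{theorem}\label{prog}
There is an increasing family of finite symmetric sets $P_t\subset\Z$, $t>0$,
containing $0$, such that $P_s+P_t\subset P_{s+t}$,
\begin{equation}\label{growth}
|P_{\lambda t}|\le(5\lambda)^d|P_t|\quad(\lambda\ge1),\qquad |P_1|=n^{1+o(1)},
\end{equation}
and $|A\cap(y_0+P_1)|\ge e^{-2d}|P_1|$ for some integer $y_0$.
\end{theorem}

\begin{proof}
By \eqref{w}, H\"older's inequality and \eqref{g},
$$
n^4\le\Big(\sum_{a\in A}w(a)\Big)^4
\le\|g\|_1^2\|g\|_2^2\int\Big|\sum_{a\in A}\xi(a)\Big|^4d\xi
\le9K^4n\int\Big|\sum_{a\in A}\xi(a)\Big|^4d\xi .
$$
So $A$ has at least $n^3/(9K^4)$ additive quadruples. The
Balog--Szemer\'edi--Gowers theorem \cite{TV} gives $Y\subset A$ with
$|Y|\ge K^{-C}n$ and $|Y+Y|\le K^C|Y|$.

For subsets of $\Z$, the main theorem of \cite{Ra} reads as follows.
\emph{Let $\eta>0$, let $|Y+Y|\le L|Y|$, and put
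$m=C_\eta(\log 2L)^{1+\eta}$. Then $Y$ is covered by at most $e^m$ translates
of a convex progression of dimension $m'\le m$ and size at most $e^m|Y|$.}
Here a convex progression is a set $\phi(Q\cap\Z^{m'})$, where
$Q\subset\R^{m'}$ is a symmetric convex body and $\phi:\Z^{m'}\to\Z$ is a
homomorphism.

Take $\eta=\eps/4$, so that $m\le d$, and put $P_t:=\phi(tQ\cap\Z^{m'})$. Some
translate of $P_1$ contains at least $e^{-d}|Y|\ge e^{-2d}|P_1|$ points of $Y$.
This also gives $|P_1|=n^{1+o(1)}$. Finally, $\lambda tQ$ is covered by
$(4\lambda+1)^{m'}$ translates of $\frac t2Q$, and two lattice points in one
translate differ by a lattice point of $tQ$. This proves \eqref{growth}.
\end{proof}

Theorem \ref{pointwise} is too weak to be compared with the edge. The main step
is to replace $\ell^2$ by $T$ outside a very small set.

\begin{theorem}\label{rare}
The number of $x\in P_1\setminus\{0\}$ with $u(x)>T$ is at most
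$\exp(-dT^8/2)\,|P_1|$.
\end{theorem}

So small a majorant makes the reflections of $\bar A$ in many different points
almost equal. To state this, put
$$I:=3\lceil T^3\rceil,\qquad r:=2^{-I}d^{-2},\qquad\delta:=\exp(-dT^4).$$

\begin{theorem}\label{mirror}
There are sets $A'\subset\Q$ and $X\subset P_r$, with
$|X|\ge\exp(-CdT^6)|P_1|$, such that for every $x\in\Q$,
\begin{equation}\label{refl}
\#\{h\in X:\ 1_{\bar A}(x+h)\ne1_{A'}(x-h)\}\le4\delta|X| .
\end{equation}
\end{theorem}

\begin{theorem}\label{edge}
No sets $A'$, $X$ have the properties listed in Theorem \ref{mirror}.
\end{theorem}

The last two statements contradict each other, and Theorem \ref{main} follows.
Theorems \ref{pointwise} and \ref{rare} are proved in Section \ref{large}, and
Theorems \ref{mirror} and \ref{edge} in Section \ref{symm}.

\section{Counting the large values of $u$}\label{large}

We use three lemmas. The first is a form of Chang's lemma \cite{Ch}.

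\begin{lemma}\label{chang}
Let $\varphi$ be a probability density on $\Gamma$ with $\|\varphi\|_2\le n^3$,
and let $y_1,\dots,y_R$ be dissociated. Then
$\sum_i|\widehat\varphi(y_i)|^2\le C\log n$.
\end{lemma}

\begin{proof}
Rudin's inequality \cite{Ru}, \cite{TV} states that
$\|\sum c_i\xi(y_i)\|_q\le C\sqrt q\,(\sum|c_i|^2)^{1/2}$ for $q\ge2$. Take
$q=\log n$. For the conjugate exponent we have
$\|\varphi\|_{q'}\le\|\varphi\|_2^{2/q}\le e^6$. Now apply H\"older's inequality
with $c_i=\overline{\widehat\varphi(y_i)}$.
\end{proof}

\begin{lemma}\label{primes}
Let $x\ne0$ and $R\ge1$, and let $\KK$ be a set of positive integers not
exceeding $n^3$. Suppose that every dissociated subset of $\{x/k:k\in\KK\}$ has
at most $R$ elements. Then at most $5R\log n$ primes divide members of $\KK$,
and
$$
\sum_{k\in\KK}\frac1k\le C\log(R\log n),\qquad
\sum_{k\in\KK}\frac{\tau(k)}k\le C\log^2(R\log n).
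$$
\end{lemma}

\begin{proof}
For as long as possible, choose $k_1,k_2,\ldots\in\KK$ so that each $k_i$ has a
prime factor $p_i$ dividing none of its predecessors. The numbers $x/k_i$ are
dissociated: if $i$ is the last index in a signed sum, its term has strictly the
least $p_i$-adic valuation. So at most $R$ numbers are chosen. Each has at most
$5\log n$ prime factors, and together they account for all the primes in
question. The two sums are bounded by $\prod(1-1/p)^{-1}$ and by its square.
The product is largest when it runs over the smallest primes, and Mertens'
theorem finishes the proof.
\end{proof}

The third lemma is the majorant principle of Hardy--Littlewood and Wiener (see
\cite[Chapter 7]{Mo}), adapted to the sets $P_t$.

\begin{lemma}\label{moment}
For every $t>0$ there is a function $\gamma_t:\Q\to[0,1]$, supported in $P_t$,
with $\gamma_t(0)=1$, with $\gamma_t\ge\frac12$ on $P_{t/d^2}$, and with
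$\sum_h\gamma_t(h)\xi(h)\ge0$ on $\Gamma$. If $F\prec v$ and $q$ is a positive
integer, then
\begin{equation}\label{mom}
\sum_{h\in P_{t/d^2}}|F(h)|^{2q}\le2\sum_{h\in P_t}|v(h)|^{2q}.
\end{equation}
\end{lemma}

\begin{proof}
We have $|P_{t/2}|\le10^d|P_{t/4}|$. Moving from $t/4$ towards $t/2$ in steps of
length $t/d^2$, we find $s$ and $s'=s+t/d^2\le t/2$ with $|P_{s'}|\le2|P_s|$.
Put $\gamma_t(h):=|P_{s'}\cap(P_{s'}+h)|/|P_{s'}|$. For $h\in P_{t/d^2}$ the
intersection contains $P_s$. The other properties of $\gamma_t$ are immediate.

The relation $\prec$ is preserved by products and complex conjugation, so
$|F|^{2q}\prec|v|^{2q}$. Integrating the nonnegative function
$\sum_h\gamma_t(h)\xi(h)$ against the two corresponding measures gives
$\sum\gamma_t|F|^{2q}\le\sum\gamma_t|v|^{2q}$, and \eqref{mom} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pointwise}]
Since $\tau(k)\le2\sqrt k$, the members of $\KK(x)$ above $n^3$ contribute at
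most $2n^{-1/2}$ to each sum. Lemma \ref{chang} with $\varphi=g/w(0)$ shows that
a dissociated subset of $\bar A$ has at most $CK^2\log n\le K^3$ elements. Now
Lemma \ref{primes} gives the bounds on $w$ and $u$.

It also shows that the members of $\KK(x)$ up to $n^3$ involve at most $K^4$
primes. The first $K^4$ primes lie below $K^5$, and $p^{1/\ell}\le e^5$ for
these. By Rankin's trick,
$$
\sum_{k\in\KK(x),\ D<k\le n^3}\frac{\tau(k)}k
\le D^{-1/\ell}\prod_{p\le K^5}\big(1-p^{1/\ell-1}\big)^{-2}
\le\frac{\ell^{C}}K\le\frac12 . \qedhere
$$
\end{proof}

To prove Theorem \ref{rare} we improve the bound $K^3$ for typical points of
$\bar A$. Put
$$S:=P_{1/(Dd^2)},\qquad\kappa:=dT^8 .$$
By \eqref{budget} and \eqref{growth}, $|S|=n^{1+o(1)}$. Call $y\in\bar A$
\textbf{rich} if $|\bar A\cap(y+S)|\ge e^{-\kappa}|S|$, and \textbf{poor}
otherwise.

\begin{lemma}\label{rich}
Every dissociated set of rich points has fewer than $R:=\lceil(\log n)^4\rceil$
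elements.
\end{lemma}

\begin{proof}
Suppose that $y_1,\dots,y_R$ are rich and dissociated. We show that the pieces
of $w$ near these points have almost disjoint spectra. We then slide enough
pieces on top of each other to violate the bound $w\le C\ell$.

Let $\gamma:=\gamma_{1/D}$, $v:=\gamma w$ and $q:=\lceil\ell dT^9\rceil$. By
\eqref{budget}, $v(0)^{2q}=n^{o(1)}\le|S|$. By \eqref{growth},
$|P_{1/D}|\le e^q|S|$. Hence \eqref{mom} and Theorem \ref{pointwise} give a
number $\Lambda=C\ell$ such that
\begin{equation}\label{level}
\E_S|F|^{2q}\le\Lambda^{2q}\qquad\text{for all }F\prec v .
\end{equation}

\emph{The spectra of the pieces.} Put $F_i(h):=\gamma(h)w(y_i+h)$ and
$\check\gamma(\xi):=\sum_h\gamma(h)\overline{\xi(h)}$. The function
$\check\gamma$ is a probability density bounded by $|P_1|\le n^2$. We have
$v=\widehat\rho$ and $F_i=\widehat{m_i\rho}$, where
$$
\rho(\xi):=\int\check\gamma(\xi\bar\zeta)g(\zeta)\,d\zeta\ge1,\qquad
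m_i(\xi):=\int\zeta(y_i)\,
\frac{\check\gamma(\xi\bar\zeta)g(\zeta)}{\rho(\xi)}\,d\zeta .
$$
For fixed $\xi$, the last fraction is a probability density in $\zeta$, with
$L^2$ norm at most $n^3$. So $|m_i|\le1$, and by Lemma \ref{chang} and the
Cauchy--Schwarz inequality,
\begin{equation}\label{disjoint}
\frac1R\sum_{i=1}^R|m_i(\xi)|\le C(\log n)^{-3/2}\qquad\text{for every }\xi .
\end{equation}

Let $B_i:=\{h\in S:y_i+h\in\bar A\}$ and $b_i(\xi):=\E_{h\in B_i}\xi(h)$. Then
$|B_i|\ge e^{-\kappa}|S|$, and $F_i\ge\frac12$ on $B_i$. Choose a unimodular
function $\Phi_i$ with $\Phi_ib_i=|b_i|$. Applying \eqref{level} to
$F=\widehat{\Phi_i\rho}$, and using $\kappa\le q$, we get
\begin{equation}\label{bi}
\int|b_i|\rho\,d\xi=\E_{B_i}F\le e^{\kappa/(2q)}\Lambda\le2\Lambda .
\end{equation}

\emph{Removing the overlaps.} Let $s:=\lceil14\Lambda\rceil$, and choose
$i_1,\dots,i_s$ independently and uniformly from $\{1,\dots,R\}$. Put
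$$
E_j:=\Big\{\xi:\sum_{j'\ne j}|m_{i_{j'}}(\xi)|\le1\Big\},\qquad
H_j:=\big(1_{E_j}m_{i_j}\rho\big)^{\wedge}.
$$
If $\xi$ lies in some $E_j$, then $\sum_{j'}|m_{i_{j'}}(\xi)|\le2$. Thus
\begin{equation}\label{two}
\sum_j1_{E_j}|m_{i_j}|\le2\qquad\text{on }\Gamma .
\end{equation}
The set $E_j$ is independent of $i_j$. By \eqref{disjoint}, it misses a given
$\xi$ with probability at most $Cs(\log n)^{-3/2}$. By \eqref{bi}, the expected
value of $|\E_{B_{i_j}}(F_{i_j}-H_j)|$ is therefore at most
$Cs\Lambda(\log n)^{-3/2}\le\frac14$. So we can fix the indices in such a way
that
\begin{equation}\label{mean}
\re\sum_{j=1}^s\E_{B_{i_j}}H_j\ge\frac s4 .
\end{equation}

\emph{Stacking the pieces.} Choose $x_1,\dots,x_s$ independently and uniformly
from $S+S$, and put $F(h):=\frac12\sum_jH_j(h+x_j)$. By \eqref{two}, $F\prec v$
for every choice.

Fix $h\in S$. Since $B_i-h\subset S+S$ and $|S+S|\le10^d|S|$, the event that
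$h+x_j\in B_{i_j}$ for all $j$ has probability at least
$(10^{-d}e^{-\kappa})^s\ge e^{-q}$. Conditionally on this event, $h+x_j$ is
uniform on $B_{i_j}$. By \eqref{mean} and Jensen's inequality, the expected
value of $|F(h)|^{2q}$ is at least $e^{-q}(s/8)^{2q}$. Averaging over $h$ and
using \eqref{level}, we obtain $s\le8\sqrt e\,\Lambda<14\Lambda$. This
contradicts the choice of $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rare}]
Let $S_0:=P_{1/(2Dd^2)}$. A translate of $S_0$ that contains a poor point $y$
lies in $y+S$. So every translate of $S_0$ contains at most
$e^{-\kappa}|S|\le10^de^{-\kappa}|S_0|$ poor points. Summing over the translates
centred in $W+S_0$, we see that a finite set $W\subset\Q$ contains at most
$10^de^{-\kappa}|W+S_0|$ poor points.

Take $W=k^{-1}\cdot P_1$, where $k\le D$. Then $k\cdot(W+S_0)\subset P_2$, so
$x/k$ is poor for at most $100^de^{-\kappa}|P_1|$ values of $x\in P_1$. Since
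$\sum_{k\le D}\tau(k)/k\le(1+\ell^2)^2$, Markov's inequality shows that
$$
\sum_{k\le D,\ x/k\text{ poor}}\frac{\tau(k)}k\le1
$$
for all but at most $e^{-\kappa/2}|P_1|$ values of $x\in P_1$.

For any $x\ne0$, the $k\le D$ with $x/k$ rich contribute $O((\log\log n)^2)$ to
the sum in \eqref{fu}, by Lemmas \ref{rich} and \ref{primes}. Those with $k>D$
contribute at most $1$, by Theorem \ref{pointwise}. Outside the exceptional set
we conclude that $u(x)\le2+O((\log\log n)^2)\le T$.
\end{proof}

\section{Reflections of $\bar A$}\label{symm}

Write $f=\widehat\sigma$. For a finite nonempty set $X\subset\Q$, put
$$N(X):=\int\big|\E_{h\in X}\xi(h)\big|\,d|\sigma|(\xi).$$
For a bounded measurable function $\Psi$ on $\Gamma$, let
$F_\Psi:=\widehat{\Psi\sigma}$. Then $|\E_XF_\Psi|\le N(X)\sup|\Psi|$, and
$\E_XF_\Phi=N(X)$ for a suitable unimodular $\Phi$. By \eqref{fu},
$F_\Phi\prec u$.

Let $q:=\lceil dT^7\rceil$. Theorems \ref{pointwise} and \ref{rare} give
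$$
\sum_{h\in P_1}u(h)^{2q}\le K^{4q}+|P_1|\,T^{2q}
+|P_1|\,e^{-dT^8/2}(C\ell^2)^{2q}\le3|P_1|\,T^{2q}.
$$
Combining this with \eqref{mom} and H\"older's inequality, we find that
\begin{equation}\label{N}
N(X)\le2T\qquad\text{if }X\subset P_{1/d^2}\text{ and }|X|\ge e^{-dT^7}|P_1| .
\end{equation}

The next proof varies $\Phi$ in the direction $\psi-\bar\psi\Phi^2$, where
$\psi$ is a character. This is in the spirit of the test functions of Cohen
\cite{Co} and Davenport \cite{Da} for Littlewood's problem.

\begin{proof}[Proof of Theorem \ref{mirror}]
Put $\eta:=10^{-5}/T$. Start from $P_r$, which has at least
$\exp(-CdT^3)|P_1|$ elements. Whenever the current set has a subset of relative
size at least $\delta$ on which $N$ is larger by more than $\eta$, pass to that
subset. During the first $10^6T^2$ steps, all the sets satisfy the hypotheses
of \eqref{N}. So the process stops within $2T/\eta$ steps. It ends at a set
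$Y\subset P_r$, with $|Y|\ge\exp(-CdT^6)|P_1|$, such that
\begin{equation}\label{stop}
N(Y')\le\min\big(N(Y)+\eta,\,2T\big)\qquad
\text{if }Y'\subset Y,\ |Y'|\ge\delta|Y| .
\end{equation}

Choose a unimodular $\Phi$ with $\E_YF_\Phi=N(Y)$. Let $X$ consist of the
$\lceil|Y|/2\rceil$ points of $Y$ where $\re F_\Phi$ is largest. By
\eqref{stop}, the average of $\re F_\Phi$ over $X$ is at most $N(Y)+\eta$. Its
average over $Y\setminus X$ is then at least $N(Y)-2\eta$. Hence
$\re F_\Phi\ge N(Y)-2\eta$ at every point of $X$.

Fix $x\in\Q$, and put $\theta(\xi):=2\im\big(\xi(x)\overline{\Phi(\xi)}\big)$.
Then $i\theta\Phi=\xi(x)-\xi(-x)\Phi^2$. With $G(y):=\re F_{\Phi^2}(-y)$, which
does not depend on $x$, this gives
$$\re F_{i\theta\Phi}(h)=f(x+h)-G(x-h)=:\Delta(h).$$
Let $\alpha=\pm1/(200T)$. We have
$|e^{i\alpha\theta}-1-i\alpha\theta|\le2\alpha^2$. For $Y'\subset X$ with
$|Y'|\ge\delta|Y|$, it follows from \eqref{stop} that
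$$
N(Y)+\eta\ge\re\E_{Y'}F_{\Phi e^{i\alpha\theta}}
\ge N(Y)-2\eta+\alpha\,\E_{Y'}\Delta-4\alpha^2T .
$$
Using both signs, we get $|\E_{Y'}\Delta|\le0.006+0.02<\frac1{20}$. So each of
the inequalities $\Delta\ge\frac1{20}$ and $\Delta\le-\frac1{20}$ holds at fewer
than $\delta|Y|\le2\delta|X|$ points of $X$. Since
$|f-1_{\bar A}|\le\frac1{100}$, the set $A':=\{y:G(y)>\frac12\}$ satisfies
\eqref{refl}.
\end{proof}

Two reflections make a translation. It remains to produce enough translations
to pass the right end of $\bar A$.

\begin{proof}[Proof of Theorem \ref{edge}]
Suppose that $A'$ and $X$ exist.

\emph{A stable sumset.} Put $L:=dT^{10}$ and $\beta:=1/(200L)$. Among the
nonempty sets $Y\subset X$, choose one that minimizes
$$\sum_{i=0}^I\log|2^i(Y-Y)|-L\log|Y| .$$
All these sumsets lie in $P_{2^{I+1}r}\subset P_1$ and have at least $|Y|$
elements. Comparison with $X$ gives
$$
(L-I-1)\log\frac{|X|}{|Y|}\le(I+1)\log\frac{|P_1|}{|X|}=O(dT^9),
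$$
so $|Y|\ge|X|/2$. Let $Z:=Y-Y$. Since $|2^IZ|\le\exp(CdT^6)|Z|$, there is a
power $j$ of $8$, with $8j\le2^I$, such that
\begin{equation}\label{doubling}
|(8j)Z|\le\exp(CdT^3)\,|jZ| .
\end{equation}
If $Y'\subset Y$ and $|Y'|\ge(1-\beta)|Y|$, then by minimality
$$
\log\frac{|jZ|}{|j(Y'-Y')|}\le\sum_{i=0}^I\log\frac{|2^iZ|}{|2^i(Y'-Y')|}
\le2L\beta=0.01 .
$$
Thus $2\cdot j(Y'-Y')$ contains at least $99\%$ of the symmetric set
$V:=2\cdot(jZ)$.

\emph{Almost periods.} Let $W\subset\Z$ be finite and nonempty, and put
$\Omega:=W+(2j)Z-Y$. We claim that at least $99\%$ of all $t\in V$ satisfy
\begin{equation}\label{period}
\#\{y\in W:\ 1_{\bar A}(y+t)\ne1_{\bar A}(y)\}\le\sqrt\delta\,|\Omega| .
\end{equation}

For $h\in Y$, let $e(h)$ be the number of $x\in\Omega$ with
$1_{\bar A}(x+h)\ne1_{A'}(x-h)$. By \eqref{refl},
$\E_{h\in Y}e(h)\le8\delta|\Omega|$. Therefore the set
$Y':=\{h\in Y:e(h)\le8\delta|\Omega|/\beta\}$ has at least $(1-\beta)|Y|$
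elements, and it suffices to treat $t=2\sum_{i=1}^j(h_i'-h_i)$ with
$h_i,h_i'\in Y'$.

For $y\in W$ put $z_0:=y$ and $z_i:=z_{i-1}+2(h_i'-h_i)$. The points
$z_{i-1}-h_i$ and $z_i-h_i'$ lie in $\Omega$, and each of them determines $y$.
So, for all but $e(h_i)+e(h_i')$ values of $y$,
$$
1_{\bar A}(z_{i-1})=1_{A'}(z_{i-1}-2h_i)=1_{A'}(z_i-2h_i')=1_{\bar A}(z_i).
$$
Summing over $i$, we bound the left side of \eqref{period} by
$16j\delta|\Omega|/\beta\le\sqrt\delta\,|\Omega|$. This proves the claim.

\emph{The last dense translate.} For $y\in\Z$ let
$\varphi(y):=|\bar A\cap(y+V)|/|V|$. First take $W=A\cap(y_0+P_1)$, as in
Theorem \ref{prog}. Then $\Omega\subset y_0+P_2$, so
$\sqrt\delta\,|\Omega|\le\sqrt\delta\,10^de^{2d}|W|\le0.01|W|$. By
\eqref{period}, $\E_W\varphi\ge0.98$. Hence the set $\{\varphi>\frac12\}$ is
nonempty. It is finite, because it lies in $\bar A-V$. Let $y$ be its largest
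element.

Now take $W=y+V$. Then $\Omega$ lies in a translate of $(4j+1)Z\subset(8j)Z$,
and \eqref{doubling} gives $\sqrt\delta\,|\Omega|\le0.01|V|$. Let $t,t'$ be
independent and uniform in $V$. By \eqref{period}, $1_{\bar A}(y+t+t')$ equals
$1_{\bar A}(y+t')$ with probability at least $0.98$. By symmetry, it equals
$1_{\bar A}(y+t)$ with probability at least $0.98$. Consequently
$$2\varphi(y)\big(1-\varphi(y)\big)\le0.04,$$
and so $\varphi(y)\ge0.96$.

The set $V$ is symmetric and has more than one element, so at least a third of
its elements are positive. In particular \eqref{period} holds for some $t>0$.
For this $t$ we have $\varphi(y+t)\ge0.95$, contrary to the choice of $y$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{The remaining gap}\label{gap}

By \cite{BK}, Theorem \ref{main} is false if the exponents may repeat, and our
argument gives no new bound for $M(n)$. For distinct exponents, the analogy with
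Chowla's problem suggests that $\log M_*(n)\ge n^c$ for some $c>0$. We have not
proved this.

The exponent $1/3$ comes from three losses in Lemma \ref{rich}. We stack about
$\ell$ pieces, each piece costs about $d$ in the order of the moment, and each
order of the moment costs a factor of about $e^\ell$ at the origin. These are
the three factors in \eqref{budget}. The theorem of \cite{Ra} enters only
through the value of $d$. Its predecessor in \cite{Sa}, with exponent $3+\eta$
in place of $1+\eta$, allows the choice $d=\ell^3T$ and
$\ell=(\log n)^{1/5-\eps}$. The same proof then gives Theorem \ref{main} with
$1/5$ in place of $1/3$.

\end{document}
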